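\documentclass{amsart}
\usepackage{amssymb,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\HHH}{\mathrm{HHH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
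\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Hilbert schemes of points on non-reduced plane curves and integral colored link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The colored ORS conjecture}
Let $C=\{f=0\}$ be a germ of a plane curve at the origin. Write $f=f_1^{m_1}\cdots f_r^{m_r}$ with the $f_i$ irreducible and distinct. The \textbf{punctual Hilbert scheme} $\Hilb^\ell(C,0)$ parametrizes the ideals of colength $\ell$ in $\CC\{x,y\}$ that contain $f$.

The germ also cuts out a link $L$ in a small sphere, with one component for each $f_i$. Color that component by the one-row Young diagram $\Sym^{m_i}$. The lowest $a$-degree part $\HHH^{a=0}(L)$ of the \textbf{colored Khovanov--Rozansky homology} has a polynomial degree $\ell$ and a homological degree $j$, normalized in Section \ref{secKR}.

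\begin{conjecture}\label{conj}
For all $\ell$ and $j$,
$$\HHH^{a=0}_{\ell,j}(L)\cong H_j(\Hilb^\ell(C,0)).$$
\end{conjecture}

For reduced curves this is the homological form \cite{GKS} of the conjecture of Oblomkov, Rasmussen and Shende \cite{ORS}. The colored form is the subject of Luan's paper \cite{Luan}. It is usually stated with cohomology over a field, which has the same dimensions.

\subsection{Known cases of the conjecture}
For reduced curves, Maulik \cite{Mau} proved that the two sides have the same Euler characteristics. Beyond this, the known results concern special curves.
\begin{enumerate}
\item For $x^p=y^q$ with $p,q$ coprime, the Hilbert schemes have affine pavings \cite{ORS}, and the link homology is computed in \cite{HM}. See \cite{Kiv} for the comparison.
\item For $y^k=0$, the two sides are computed in \cite{Bej} and \cite{Hog}.
\item Luan \cite{Luan} verified the conjecture for $xy^v=0$, and predicted the link homology for $x^2y^v=0$. Huang, Jiang and Oblomkov \cite{HJO} treat all the curves $x^uy^v=0$, and predict the colored homology of the Hopf link on the assumption of the conjecture.
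\end{enumerate}
The statement in \cite{ORS} uses weight polynomials in place of homology. Su \cite{Su} recently disproved that version, by finding a branch whose link has homology in odd degrees. His example does not contradict Conjecture \ref{conj}. It does show that the conjecture cannot be proved in general by affine pavings.

\subsection{Braid varieties}
A positive braid has a braid variety, and the weight filtration on its rational cohomology computes $\HHH^{a=0}$; see \cite{STZ,GL,Tri,CGGS}. Non-abelian Hodge theory is expected to relate braid varieties to affine Springer fibers. This expectation appears in \cite{STZ}, is formulated as a conjecture by Trinh \cite{Tri}, and is developed for homogeneous fibers in \cite{BBMY}. We follow this idea. However, a homotopy equivalence of this kind sees only the single degree $2\ell-j$, and the problem is to recover $\ell$ and $j$ separately.

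\subsection{Methods of this paper}
We make the comparison twice, over the complex numbers $\CC$ and over the quaternions $\HH$. Determinantal representations of $f$ correspond to the complex braid variety, and Pfaffian representations correspond to the quaternionic one. In the first comparison a class of bidegree $(\ell,j)$ has degree $2\ell-j$. In the second it has degree $4\ell-j$.

A circle acts on each quaternionic space, and its fixed locus is the complex space. Restricting an equivariant class to the fixed locus gives a polynomial in the equivariant parameter. We show, on each side, that the degree of this polynomial detects $\ell$. Neither weights nor the decomposition theorem enter, so the argument works over $\ZZ$.

Leading coefficients are used in a similar way for real loci in the theory of conjugation spaces \cite{HHP}, and the doubling of degrees over $\HH$ is exploited in \cite{CMNO}. The description of ideals by a matrix and a vector is that of \cite{GK}. Correspondences of nested ideals in a smooth family are used in \cite{Ren}.

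\subsection{Results of this paper}

\subsubsection{The conjecture for all plane curve germs}

\begin{theorem}\label{main}
Let $C$ be any germ of a plane curve, reduced or not, and let $L$ be its link, colored by the multiplicities of the branches. For all $\ell$ and $j$ there is an isomorphism of abelian groups
$$H_j(\Hilb^\ell(C,0);\ZZ)\cong\HHH^{a=0}_{\ell,j}(L;\ZZ).$$
\end{theorem}

So Conjecture \ref{conj} holds, torsion included. We do not treat the extension in \cite{ORS} to higher $a$-degrees and nested Hilbert schemes.

\subsubsection{Pfaffian representations}
The topological input is the following statement, whose notation is explained in Sections \ref{secrep} and \ref{secbraid}.

\begin{theorem}\label{mainhtpy}
Let $f$ be reduced, with braid $\beta$, and let $\FF$ be $\CC$ or $\HH$. The space of determinantal representations of $f$ (for $\FF=\CC$), or of Pfaffian representations (for $\FF=\HH$), over a small closed disc is homotopy equivalent to $K_\FF\times_{T_\FF}X_\FF(\beta)$.
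\end{theorem}

\subsubsection{Consequences}

\begin{corollary}
The integral homology of $\Hilb^\ell(C,0)$ depends only on the link of $C$ and the multiplicities of its branches.
\end{corollary}

\begin{corollary}
For all $u$ and $v$, the $(\Sym^u,\Sym^v)$-colored Hopf link has
$$\HHH^{a=0}\cong\bigoplus_\ell H_*(\Hilb^\ell(\{x^uy^v=0\},0)).$$
In particular, the series computed in \cite{Luan} for $u=2$ is its Poincar\'e series, as conjectured there.
\end{corollary}

Theorem \ref{main} also explains Su's example. His odd classes are odd homology classes of the Hilbert schemes, which the weight polynomial counts with a sign.

\section{Khovanov--Rozansky homology of a colored algebraic link}\label{secKR}

Let $R=\ZZ[x_1,\dots,x_n]$ with $\deg x_i=1$, and let $B_i=R\otimes_{R^{s_i}}R$. Let $\beta=\sigma_{i_1}\cdots\sigma_{i_N}$ be a positive braid word. Its Rouquier complex $\mathsf C_\beta$ is the tensor product of the multiplication maps $[B_{i_c}\to R]$, with $R$ in homological degree $0$. Its terms are the bimodules $B_I=\bigotimes_{c\in I}B_{i_c}$ for $I\subset\{1,\dots,N\}$, placed in homological degree $|I|$.

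\begin{definition}[\cite{Kho}]
The group $\HHH^{a=0}_{\ell,j}(\beta)$ is the degree $\ell$ part of $H_j(\Hom_{R\otimes R}(R,\mathsf C_\beta))$. We abbreviate it to $\HHH_{\ell,j}$.
\end{definition}

\begin{theorem}[\cite{Hog}]\label{projector}
There is a complex $\mathbf P_m$ of Soergel bimodules over $\ZZ$ on $m$ strands which, up to homotopy, is idempotent and slides past crossings. It receives a map from the Rouquier complex of the $k$-th power of the full twist. The cone of this map is homotopy equivalent to a complex whose lowest homological degree tends to infinity with $k$.
\end{theorem}

The colored homology is defined by the same formula, after replacing the $i$-th component by $m_i$ parallel copies and inserting $\mathbf P_{m_i}$.

Choose coordinates in which $f$ is a monic polynomial in $y$ with $f(0,y)=y^n$. If $f$ is reduced, its roots $y_1(x),\dots,y_n(x)$ over a small circle form a braid $\beta$ with closure $L$. Each difference $y_i-y_j$ is a Puiseux series of positive order. So its argument increases along the circle, and $\beta$ is positive.

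\begin{proposition}\label{reduction}
If Theorem \ref{main} holds for reduced germs, then it holds for all germs.
\end{proposition}

\begin{proof}
For large $k$ the polynomial
$$f^{(k)}=\prod_i\prod_{a=1}^{m_i}f_i(x,y-ax^k)$$
is reduced, and it is congruent to $f$ modulo $x^k$. An ideal of colength $\ell$ contains $x^\ell$. So $f$ and $f^{(k)}$ have the same $\ell$-th Hilbert scheme when $k\ge\ell$.

The braid of $f^{(k)}$ is the cable of the braid of $f_1\cdots f_r$, with $k$ full twists on each cabled strand. By Theorem \ref{projector}, for fixed $j$ and large $k$ we may replace these twists by projectors without changing $\HHH_{\ell,j}$. We may then merge the projectors along each component.
\end{proof}

From now on $f$ is reduced. If $n=1$, both sides of Theorem \ref{main} are $\ZZ$ for $j=0$ and vanish otherwise. So we assume $n\ge2$. We write $c\geq1$ for the order at $x=0$ of the discriminant of $f$.

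\section{Determinantal and Pfaffian representations}\label{secrep}

\begin{notation}
Give $\CC^n\oplus(\CC^n)^*$ its standard symplectic form $\omega$ and its standard Hermitian form.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\FF$ & $\kappa$ & $E_\FF$ & $G_\FF$ & $K_\FF$ & $T_\FF$ & $\fp_\FF$\\
\hline
$\CC$ & $1$ & $\CC^n$ & $GL_n(\CC)$ & $U(n)$ & $U(1)^n$ & all endomorphisms\\
$\HH$ & $2$ & $\CC^n\oplus(\CC^n)^*$ & $Sp_{2n}(\CC)$ & $Sp(n)$ & $Sp(1)^n$ & $\omega$-self-adjoint endomorphisms\\
\hline
\end{tabular}
\end{center}
We drop the subscript when a statement applies to both rows. For $A\in\fp$, let $\chi(A)$ be the monic polynomial of degree $n$ in $y$ with $\chi(A)^\kappa=\det(y-A)$. It annihilates $A$, and for $\FF=\HH$ it is a Pfaffian. A \textbf{representation} of $f$ is a $\fp$-valued holomorphic function $A(x)$ with $\chi(A)=f$.
\end{notation}

Let the circle $\bS$ act on $E_\HH$ with weight $0$ on $\CC^n$ and weight $1$ on $(\CC^n)^*$. If we identify $E_\HH$ with $\HH^n$, this is the action by automorphisms of $\HH$ that fix $\CC$. The fixed loci of $\bS$ in the second row of the table form the first row, with $A\in\fp_\CC$ embedded as $A\oplus A^t$. The weights on $\fp_\HH$ are $0$ and $\pm1$. Put
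$$\tilde K=K_\HH\rtimes\bS,\qquad \tilde T=T_\HH\rtimes\bS,\qquad H^*_\bS(pt)=\ZZ[\tau].$$
All homology has coefficients in $\ZZ$.

\begin{definition}
Let $V$ be a graded abelian group and $\tilde V$ a graded $\ZZ[\tau]$-module, with $\deg\tau=2$. Let $\Phi:\tilde V\to V[\tau]$ be a homogeneous $\ZZ[\tau]$-linear map. The \textbf{leading filtration} of $V$ is the increasing filtration
$$P_\ell V^e=\{\text{coefficient of $\tau^\ell$ in }\Phi(u)\ :\ u\in\tilde V^{e+2\ell},\ \deg_\tau\Phi(u)\le\ell\}.$$
\end{definition}

\begin{definition}\label{defV}
Let $\cA^m$ be the space of $\fp$-valued polynomials in $x$ of degree less than $m$. Let $\cX^m\subset\cA^m$ be defined by $\chi(A)\equiv f\bmod x^m$. Put
$$V^e=H^{e+2nm}_{U(n)}(\cA^m_\CC,\cA^m_\CC\setminus\cX^m_\CC),\qquad
\tilde V^e=H^{e+2nm}_{\tilde K}(\cA^m_\HH,\cA^m_\HH\setminus\cX^m_\HH),$$
and let $\Phi:\tilde V\to V[\tau]$ be the restriction map.
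\end{definition}

\begin{example}
For $f=y$ we would get $V=\ZZ[x_1]$ and $\tilde V=\ZZ[p,\tau]$, where $p=c_2(E_\HH)$ and $\Phi(p)=x_1(\tau-x_1)$. So $P_\ell V$ is spanned by $1,x_1,\dots,x_1^\ell$.
\end{example}

We will compute $P_\ell V^{2\ell-j}/P_{\ell-1}V^{2\ell-j}$ in two ways, and obtain the two sides of Theorem \ref{main}.

\section{Stratification by Hilbert schemes}\label{secstrat}

Fix a large integer $\ell_0$, and an integer $m>c$ divisible by $2(\ell_0+1)!$. Let $\cW$ be the vector space of pairs $(A,v)$, where $A\in\cA^m$ and $v$ is an $E$-valued polynomial of degree less than $m$. Let $W\subset\cW$ be the preimage of $\cX^m$. Then $V^e$ and $\tilde V^e$ are the equivariant Borel--Moore homology groups of $W$ in degree $2(\dim\cW-nm)-e$. The map $\Phi$ is the Gysin map of $\cW_\CC\subset\cW_\HH$. We use the grading $e$ also for locally closed subsets of $W$.

\subsection{The ideal of a pair}

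\begin{definition}
Let $I(A,v)$ be the ideal generated by $\chi(A)$ and the coordinates of the polynomial vector $\chi(A)(y-A)^{-1}v$. Let $\ell(A,v)$ be its colength in $\CC[\![x]\!][y]$. Let $W_\ell\subset W$ be the locus where $\ell(A,v)=\ell$.
\end{definition}

\begin{lemma}\label{dual}
Let $\cO$ be a completion of $\CC[x]$, and put $\cR=\cO[y]/\chi(A)$. The coefficient of $y^{n-1}$ identifies $\cR$ with its $\cO$-dual. The transpose of the map $\cR\to E\otimes\cO$, $p\mapsto p(A)v$, has image $I(A,v)\cR$.
\end{lemma}

\begin{proof}
Write $\chi=\chi(A)$ and $(\chi(y)-\chi(z))/(y-z)=\sum b_i(y)z^i$. The $b_i$ form the basis dual to the $y^i$. So the transpose sends a functional $\xi$ to $\sum b_i(y)\xi(A^iv)=\xi(\chi(y)(y-A)^{-1}v)$.
\end{proof}

We now allow the points to move. For $Z\in\Hilb^\ell(\CC^2)$ with $\ell\le\ell_0$, let $\varpi$ be $x$ times the characteristic polynomial of $x$ on $\cO_Z$. Put $k=m/(\ell+1)\geq2$, so that $\varpi^k$ has degree $m$.

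\begin{definition}
Let $\cC_\ell$ be the variety of pairs $(Z,\bar\chi)$, where $\bar\chi$ is a monic polynomial of degree $n$ in $y$ over $\CC[x]/\varpi^k$ that vanishes on $Z$.

Let $\cZ_\ell\subset\cW\times\Hilb^\ell(\CC^2)$ be the locus where $I(A,v)\subset I_Z$ and the colength of $I(A,v)$ along $\varpi=0$ is at most $\ell_0$. Let $\cZ^\circ_\ell$ be the open subset where this colength is $\ell$. Both have the reduced structure. Define $q:\cZ_\ell\to\cC_\ell$ by $q(A,v,Z)=(Z,\chi(A))$.
\end{definition}

The variety $\cC_\ell$ is an affine bundle over the open set where $1,\dots,y^{n-1}$ generate $\cO_Z$ over $\CC[x]$. So it is smooth and irreducible of dimension $\ell+nm$. It contains $\Hilb^\ell(C,0)$ as the closed subset where $\varpi=x^{\ell+1}$ and $\bar\chi=f$. The preimage of this subset in $\cZ_\ell^\circ$ projects homeomorphically onto $W_\ell$.

\begin{lemma}\label{smooth}
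The map $q:\cZ^\circ_\ell\to\cC_\ell$ is smooth with connected fibers, and
$$\dim\cZ^\circ_\ell=\dim\cW-(\kappa-1)\ell.$$
Pullback by $q$ identifies $H_*(\Hilb^\ell(C,0))[\tau]$ with the $(K\rtimes\bS)$-equivariant Borel--Moore homology of $W_\ell$. It places $H_j$ in degree $e=2\kappa\ell-j$.
\end{lemma}

\begin{proof}
Let $\cO=\varprojlim\CC[x]/\varpi^a$. Lift $\bar\chi$ to $\chi\in\cO[y]$ and put $\cR=\cO[y]/\chi$. The $\cO$-dual $M$ of $I_Z\cR$ is an $\cR$-module with $\varpi M\subset\cR\subset M$. As an $\cO$-module, $I_Z\cR$ consists of the polynomials of degree less than $n$ in $y$ that vanish on $Z$. So the free $\cO$-module $M$ and its element $1$ do not depend on $\chi$. Choose a basis of $M$, Zariski locally on $\cC_\ell$. Let $A_\chi$ be the matrix of $y$, and let $v_0$ be the vector of $1$.

By Lemma \ref{dual}, a pair over $\cO$ with $\chi(A)=\chi$ has $I(A,v)=I_Z$ exactly when
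$$\iota(p/\varpi)=p(A)v/\varpi$$
defines a split injection $\iota:M\to E\otimes\cO$. For $\FF=\HH$ the image of $\iota$ is Lagrangian, because $\omega(A^av,A^bv)=0$. So these pairs are
$$(gA_\chi g^{-1},\,gv_0)\quad\text{for }\FF=\CC,\qquad
\left(g\begin{pmatrix}A_\chi&\Xi\\0&A_\chi^t\end{pmatrix}g^{-1},\ g\begin{pmatrix}v_0\\0\end{pmatrix}\right)\quad\text{for }\FF=\HH,$$
where $g\in G(\cO)$ and $\Xi$ is skew-symmetric.

Modulo $\varpi^k$ these pairs depend only on $(\chi,g,\Xi)$ modulo $\varpi^{k+1}$. By Nakayama's lemma, the condition $I(A,v)=I_Z$ depends only on $(A,v)$ modulo $\varpi^2$. Identify $\cO/\varpi^k$ with the polynomials of degree less than $m$. The formulas then define a morphism onto $\cZ^\circ_\ell$ from a variety that is smooth over $\cC_\ell$ with connected fibers. This morphism has Zariski local sections: take $\chi=\chi(A)$, and complete $\iota$ to an element $g$. A retract of a smooth morphism is smooth, so $q$ is smooth.

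We compute the dimension where $Z$ consists of points $(x_a,y_a)$ with distinct $x_a$ and $\bar\chi$ is general. Each point imposes $1+\kappa$ conditions: $y_a$ is an eigenvalue of $A(x_a)$, and $v(x_a)$ has no component in that eigenspace. These conditions are independent since $m\geq\ell$. So the dimension is $\dim\cW+2\ell-(1+\kappa)\ell$.

Finally, let $O\subset\Hilb^\ell(C,0)$ be a small open set. Allowing $A$ and $v$ to be power series multiplies its preimage in $W_\ell$ by a vector space. By the description above, the result is an iterated affine bundle over the space of pairs $(Z,\iota(0))$. Here $\iota(0)$ is a basis of $E_\CC$ or a Lagrangian frame in $E_\HH$, and such frames retract onto a free orbit of $K$. So the Borel construction of $W_\ell$ is, locally over the Hilbert scheme, fiber homotopy equivalent to $O\times B\bS$. As $q$ is smooth of relative dimension $\dim\cW-nm-\kappa\ell$, the last two claims follow.
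\end{proof}

\begin{lemma}\label{range}
We have $\dim W\le\dim\cW-nm$. The difference $\dim\cW-nm-\dim W_{>\ell_0}$ tends to infinity with $\ell_0$, uniformly in $m$.
\end{lemma}

\begin{proof}
Fix $A\in\cX^m$. The discriminant of $\chi(A)$ has order $c$. So the normalization $\tilde\cR$ of $\cR=\CC[\![x]\!][y]/\chi(A)$ satisfies $x^c\tilde\cR\subset\cR$. Hence $E[\![x]\!]$ lies between $x^c\tilde E$ and $\tilde E$, for a free $\tilde\cR$-module $\tilde E$.

By Lemma \ref{dual}, $\ell(A,v)$ is the index of $\cR v$ in its saturation. Up to an error bounded in terms of $n$ and $c$, this is the sum over the branches of the vanishing orders of $v\in\tilde E$. So there is a constant $c'$, independent of $A$ and $m$, with two properties. A general $v$ has $\ell(A,v)\le c'$, and the $v$ with $\ell(A,v)>\ell_0$ have codimension at least $\ell_0/n-c'$.

The first property and Lemma \ref{smooth} bound $\dim W$, since $\dim\Hilb^\ell(C,0)\le\ell$. The second then bounds $\dim W_{>\ell_0}$.
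\end{proof}

So in any given range of degrees, for large $\ell_0$, we may replace $W$ by its open subset $W_{\le\ell_0}$. We do so for the rest of this section.

\subsection{Lifting classes from the strata}

\begin{lemma}\label{nested}
We have $\dim\cZ_{\ell,\CC}\le\dim\cW_\CC$.
\end{lemma}

\begin{proof}
Consider pairs $Z\subset Z'\subset\CC^2$ of lengths $\ell\le\ell'$, with $a$ and $a'$ support points. The punctual Hilbert scheme of $d$ points in the plane has dimension $d-1$ \cite{Bri}. So these pairs form a family of dimension at most $(\ell'+a')+(\ell-a)$. This is at most $2\ell'$, because $a'-a\le\ell'-\ell$.

Every point of $\cZ_{\ell,\CC}$ comes from a point $(A,v,Z')$ of some $\cZ^\circ_{\ell',\CC}$ and a subscheme $Z\subset Z'$. By Lemma \ref{smooth}, $\cZ^\circ_{\ell',\CC}$ is smooth over $\Hilb^{\ell'}(\CC^2)$ of relative dimension $\dim\cW_\CC-2\ell'$. The bound follows.
\end{proof}

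\begin{proposition}\label{lifts}
There are additive maps $\alpha\mapsto u_\alpha\in\tilde V^{4\ell-j}$ and $\alpha\mapsto v_\alpha\in V^{2\ell-j}$ on $H_j(\Hilb^\ell(C,0))$ such that
$$\Phi(u_\alpha)=\tau^\ell v_\alpha+\text{lower powers of }\tau.$$
Both maps factor through the homology of $W_{\ge\ell}$, and give $\pm q^*\alpha$ on $W_\ell$.
\end{proposition}

\begin{proof}
Since $\cC_\ell$ is smooth, we may regard $\alpha$ as a cohomology class of $\cC_\ell$ supported on $\Hilb^\ell(C,0)$. Let $\zeta$ be the equivariant fundamental class of the closure of $\cZ^\circ_{\ell,\HH}$ in $\cZ_{\ell,\HH}$. The projection $p$ from $q^{-1}(\Hilb^\ell(C,0))\subset\cZ_\ell$ to $W_{\ge\ell}$ is proper. Put
$$u_\alpha=p_*(q^*\alpha\cap\zeta).$$
Then $\Phi(u_\alpha)=p_*(q^*\alpha\cap\zeta')$, where $\zeta'$ is the Gysin pullback of $\zeta$ to $\cZ_{\ell,\CC}$.

Write $\zeta'=\sum\tau^i\zeta_i$. The class $\zeta_i$ has complex dimension $\dim\cW_\CC-\ell+i$, so it vanishes for $i>\ell$ by Lemma \ref{nested}. Put $v_\alpha=p_*(q^*\alpha\cap\zeta_\ell)$.

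The variety $\cZ^\circ_{\ell,\CC}$ is the fixed locus of $\bS$ in the smooth variety $\cZ^\circ_{\ell,\HH}$. So on this variety $\zeta'$ is the Euler class of an excess bundle. That bundle has rank $\ell$ and weights $\pm1$. Hence $\zeta_\ell$ restricts to $\pm[\cZ^\circ_{\ell,\CC}]$, which proves the last claim.
\end{proof}

\begin{theorem}\label{hilbside}
Fix $\ell$ and $j$, and let $m$ be sufficiently divisible. Then
$$P_\ell V^{2\ell-j}/P_{\ell-1}V^{2\ell-j}\cong H_j(\Hilb^\ell(C,0)).$$
The lowest nonzero degree of $V$ and of $\tilde V$ is $0$.
\end{theorem}

\begin{proof}
By Lemma \ref{smooth} and Proposition \ref{lifts}, the long exact sequences of the pairs $W_{\ge a+1}\subset W_{\ge a}$ split. So $V$ is the direct sum of the groups $H_*(\Hilb^a(C,0))$, embedded by $\alpha\mapsto v_\alpha$. Likewise each $u\in\tilde V$ is uniquely a sum $\sum\tau^iu_{\alpha(a,i)}$, with $\alpha(a,i)\in H_*(\Hilb^a(C,0))$.

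Let $d$ be the largest value of $a+i$ with $\alpha(a,i)\ne0$. Then $\Phi(u)$ has degree $d$, with the nonzero leading coefficient $\sum_av_{\alpha(a,d-a)}$. So $P_\ell V$ is the sum of the summands with $a\le\ell$. The last claim follows from Lemma \ref{range} and the summand $a=0$.
\end{proof}

\section{Complex and quaternionic braid varieties}\label{secbraid}

\subsection{Two spectral sequences}
Let $F_0$ be the standard complete flag in $\FF^n$, and let $F_-$ be the opposite coordinate flag.

\begin{definition}
For $I\subset\{1,\dots,N\}$, let $BS_I$ be the manifold of sequences of flags $F_1,\dots,F_N$ in $\FF^n$ such that $F_a$ differs from $F_{a-1}$ at most in the $i_a$-th subspace, and $F_a=F_{a-1}$ for $a\notin I$. Let $X_I\subset BS_I$ be the open subset where $F_N$ is transverse to $F_-$. The \textbf{braid variety} $X=X_\FF(\beta)$ is the open subset of $X_{\{1,\dots,N\}}$ where $F_a\neq F_{a-1}$ for all $a$. Put
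$$U^e=H^{N+e}_{T_\CC,c}(X_\CC),\qquad\tilde U^e=H^{N+e}_{\tilde T,c}(X_\HH),$$
and let $\Psi:\tilde U\to U[\tau]$ be the restriction map.
\end{definition}

The usual coordinates embed $X$ as an open subset of $\FF^N$, on which $T\rtimes\bS$ acts linearly. The variety $X_\CC$ is the complement of a hypersurface.

Fixing the positions of all the $F_a$ relative to $F_-$ divides $BS_I$ into invariant cells $\FF^d$. Indeed, on each line $\FF\mathbb P^1$ of choices, one point has a special position and the others share a common position. Each cell contains one sequence of coordinate flags. The set $X_I$ is a union of cells that includes the open one. In particular $X_\HH$ has a complement of real codimension at least $4$ in $\HH^N$, so it is simply connected.

\begin{lemma}\label{bs}
We have $H^*_{T_\CC,c}(X_{I,\CC})=\Hom(R,B_I)$ with degrees multiplied by $2$, and $H^*_{\tilde T,c}(X_{I,\HH})=\Hom(R,B_I)[\tau]$ with degrees multiplied by $4$. Restriction sends an element $b\in\Hom(R,B_I)$ of degree $\ell$ to $\tau^\ell b$ plus lower powers of $\tau$.
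\end{lemma}

\begin{proof}
By the cell decomposition, the equivariant cohomology of $BS_I$ and of $BS_I\setminus X_I$ is even and free over that of a point. So it injects into the cohomology of the coordinate points.

Consider the Euler classes of the graded lines of the flags $F_a$. They satisfy the relations of $B_I$, because they do so at every coordinate point. By the Leray--Hirsch theorem, the cohomology of $BS_I$ is $B_I$ over $\CC$ and $B_I[\tau]$ over $\HH$.

The cohomology of $X_I$ with compact supports is the kernel of restriction to the complement. It therefore consists of the classes that vanish at the coordinate points with $F_N\ne F_0$. These are the classes on which the left and right actions of $R$ agree.

Finally, a quaternionic line restricts to the sum of a complex line and its dual twisted by $\bS$. So restriction replaces each Euler class $x$ by $x(\tau-x)$.
\end{proof}

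Resolve the extension by zero of the constant sheaf on $X$ by the constant sheaves on the $X_I$. We obtain spectral sequences
$$\mathsf E_2=\HHH\Rightarrow U,\qquad\tilde{\mathsf E}_2=\HHH[\tau]\Rightarrow\tilde U.$$
The group $\HHH_{\ell,j}$ lies in degree $2\ell-j$ in the first and in degree $4\ell-j$ in the second. The abutments have increasing filtrations $\Gamma_j$, and $\Psi$ is compatible with the spectral sequences.

\subsection{Degeneration over the integers}
We use the formality theorem of Achar and Riche. It applies to every prime $p$, because all primes are good for a general linear group.

\begin{theorem}[\cite{AR}]\label{formality}
Let $D$ be the bounded derived category of $\ZZ_p$-sheaves on the complete flag variety of $\CC^d$ that are constructible for the Schubert cells. Let $\cE$ be the sum of its indecomposable parity complexes, and let $\mathbf E=\Hom^*(\cE,\cE)$ with zero differential. There is a triangulated equivalence from $D$ to the perfect derived category of $\mathbf E$ that takes $\cE$ to $\mathbf E$.
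\end{theorem}

\begin{proposition}\label{degenerate}
Both spectral sequences degenerate at the second page.
\end{proposition}

\begin{proof}
By Lemma \ref{bs}, the map $\tilde{\mathsf E}_2\to\mathsf E_2[\tau]$ is injective. So it is enough to treat $\mathsf E$, and we may use coefficients in $\ZZ_p$ for each $p$.

\textbf{Step 1, sheaves.} Let $\cE_I$ be the direct image of the constant sheaf under the map $F_N$ from $BS_{I,\CC}$ to the flag variety. It is a parity complex. A one-parameter subgroup contracts the flags transverse to $F_-$ onto $F_0$. So $H^*_{T_\CC,c}(X_{I,\CC})=\Hom^*(\cE_\emptyset,\cE_I)$ in the Borel-equivariant derived category. Our spectral sequence is obtained by applying $\Hom^*(\cE_\emptyset,-)$ to a filtered object $\mathcal K$, with graded pieces $\bigoplus_{|I|=j}\cE_I[j]$.

\textbf{Step 2, a larger flag variety.} Fix a large integer $b$. In the flag variety of $\CC^{nb}$, let $Q$ be the constant sheaf on the smooth Schubert variety
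$$\{F:\ F^i\subset\CC^{ib}\text{ for }i\le n\}.$$
Convolution in the first $n$ steps of the flag gives a filtered object $Q*\mathcal K$ of $D$, built from the parity complexes $Q*\cE_I$. We claim that the spectral sequence $\mathsf E^Q$ of $\Hom^*(Q,Q*\mathcal K)$ degenerates at the second page.

By Theorem \ref{formality}, we can represent $Q*\mathcal K$ as an iterated cone $\bigoplus\Pi_j[j]$ of graded projective $\mathbf E$-modules. Its differential is $d_1+d_2+\cdots$, where $d_r$ lowers $j$ by $r$. The complex $(\Pi,d_1)$ is the convolution of $Q$ with a Rouquier complex, and Rouquier complexes are invertible in the homotopy category of parity complexes \cite[\S4]{AR}. Since $Q$ lies in one homological degree, every chain map from $(\Pi,d_1)$ to itself that changes $j$ is null-homotopic.

The first nonzero $d_r$ with $r\ge2$ is such a chain map. Conjugating the differential by $1+h$, for a suitable null-homotopy $h$, removes $d_r$ and preserves the filtration. After finitely many steps only $d_1$ remains. This proves the claim.

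\textbf{Step 3, comparison.} Convolution with $Q$ gives a map $\mathsf E\to\mathsf E^Q$. Follow it by restriction to the open set where $\dim(F^n\cap\CC^{ib})\le i$ for all $i$. There the support of $Q$ is
$$O=\{F:\ F^i=F^n\cap\CC^{ib}\text{ for }i\leq n\},$$
and $Q*\cE_I$ is the twist of $\cE_I$ on the bundle over $O$ of flags in $F^n$. Since $\Hom(R,B_I)$ is free over $R$, the composite is the natural map $\mathsf E_1\to H^*(O)\otimes_R\mathsf E_1$.

The variety $O$ is a flag bundle over an iterated affine bundle over $(\mathbb P^{b-1})^n$. So $R/(x_1^b,\dots,x_n^b)$ is a direct summand of the $R$-module $H^*(O)$. Hence $\mathsf E_2\to\mathsf E_2^Q$ is injective in polynomial degrees less than $b$. As $b$ is arbitrary, $\mathsf E$ degenerates.
\end{proof}

\begin{theorem}\label{knotside}
For the leading filtration defined by $\Psi$,
$$P_\ell U^{2\ell-j}/P_{\ell-1}U^{2\ell-j}\cong\HHH_{\ell,j}.$$
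The lowest nonzero degree of $U$ and of $\tilde U$ is $0$.
\end{theorem}

\begin{proof}
Put $e=2\ell-j$ and $d=4\ell-j$. By Proposition \ref{degenerate}, $\Gamma_jU^e/\Gamma_{j-2}U^e=\HHH_{\ell,j}$. So it suffices to prove $P_\ell U^e=\Gamma_jU^e$.

Let $u\in\tilde U^d$ be nonzero with $\deg_\tau\Psi(u)\le\ell$, and let $j'$ be minimal with $u\in\Gamma_{j'}$. The symbol of $u$ is a sum of terms $\tau^i\alpha_a$, with $\alpha_a\in\HHH_{a,j'}$ and $4a+2i-j'=d$. Different terms have different values of $a+i$. By Lemma \ref{bs}, each nonzero term therefore has $a+i\le\ell$. So $j'\le4\ell-d=j$, and all coefficients of $\Psi(u)$ lie in $\Gamma_j$.

For the reverse inclusion, we show that the truncation of $\Psi$,
$$\Gamma_j\tilde U^d\longrightarrow\bigoplus_{i\ge\ell}\tau^i\,\Gamma_jU^{d-2i},$$
is surjective. We may check this on the graded piece of each index $j'\le j$. There the target is spanned by terms $\tau^i\alpha_a$ with $2a+2i=d+j'\le4\ell$. Since $i\ge\ell$, this forces $a\le i$. So $\tau^{i-a}\alpha_a$ is defined, and it maps to $\tau^i\alpha_a$ plus lower powers of $\tau$. Surjectivity follows by induction on $i$.

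Since $X_\CC$ is smooth and affine of dimension $N$, we have $U^e=0$ for $e<0$. So $\HHH_{\ell,j}=0$ for $j>2\ell$. Together with $\HHH_{0,0}=\ZZ$, this gives the last claim.
\end{proof}

\section{Normal representations}\label{secnormal}

It remains to identify $\Phi$ with $\Psi$, up to lower powers of $\tau$. We first replace $\cX^m$ by a compact space. In this section every construction is $\tilde K$-equivariant for $\FF=\HH$, and the case $\FF=\CC$ is obtained by taking fixed points.

Rescale $x$ so that $f$ is holomorphic near $|x|\le20$ and has distinct roots there for $x\neq0$. Let $\cO_r$ be the Banach algebra of power series that converge absolutely on $|x|\le r$. Take $m=kc$ with $k\ge3$. Let $\cB$ be a small ball around $f$ in the space of polynomials $f+b$ with $\deg_xb<m$ and $\deg_yb<n$. We shrink $\cB$ whenever necessary.

\begin{definition}
For $r\le10$, put $\cU_r=\{A\in\fp(\cO_r):\chi(A)\in\cB\}$. Let $\cN_r\subset\cU_r$ consist of those $A$ that commute with $A^*$ on the circle $|x|=r$. Let $\cX_r\subset\cU_r$ and $Y_r\subset\cN_r$ be the fibers over $f$.
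\end{definition}

\begin{lemma}\label{normal}
The space $\cN_r$ is a finite-dimensional real analytic manifold, proper over $\cB$. For all $r,r'\le10$ it is contained in $\cU_{r'}$, and the inclusion is an equivariant homotopy equivalence over $\cB$.
\end{lemma}

\begin{proof}
The derivative of $\chi$ in the direction $p(A)$, for $p\in\cO_r[y]$, is $-p\,\partial_y\chi$ modulo $\chi$. These values include all multiples of the discriminant, which has $c\le m$ zeros in the disc. So $\chi$ is transverse to $\cB$, and $\cU_r$ is a Banach manifold.

For $A\in\cU_r$, define a Hermitian metric $H_A$ on $E$ over the circle. It makes the eigenspaces of $A$ orthogonal. On each eigenspace it is the multiple of the standard metric for which $\omega$ has norm one. By Wiener--Hopf factorization \cite{CG}, $H_A=g^*g$ for a unique invertible matrix $g$ over $\cO_r$ with $g(0)$ positive. This $g$ depends real analytically on $A$, and by uniqueness it lies in $G(\cO_r)$. Put $n_r(A)=gAg^{-1}$.

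The map $n_r$ retracts $\cU_r$ onto $\cN_r$. Using the powers $H_A^s$ for $0\le s\le1$, we see that it is homotopic to the identity. The image of an analytic retraction is a submanifold \cite{Car}.

Let $A\in\cN_r$. On the circle its norm is its spectral radius, so $A$ is uniformly bounded on the disc. Shrink $\cB$ so that the roots $y_i$ are distinct on $r^2/20\le|x|\le20$. The spectral projectors $\pi_i$ of $A$ are then uniformly bounded on $r^2/20\le|x|\le r$. They are self-adjoint on $|x|=r$. By Schwarz reflection, $A=\sum y_i\pi_i$ extends to $|x|\le20$ with a uniform bound.

So $\cN_r\subset\cU_{r'}$, and $\cN_r$ is proper over $\cB$ by Montel's theorem. A locally compact Banach manifold has finite dimension. If $r\le r'$, the maps $n_s$ for $r\le s\le r'$ join the retraction $n_r$ of $\cU_{r'}$ to $n_{r'}$, which is homotopic to the identity. The case $r\ge r'$ follows from this one, using the inclusions $\cN_{r'}\subset\cU_r\subset\cU_{r'}$.
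\end{proof}

\begin{proposition}\label{jets}
Truncation modulo $x^m$ is a map of pairs
$$J:(\cN_1,\cN_1\setminus Y_1)\to(\cA^m,\cA^m\setminus\cX^m)$$
that induces an isomorphism in equivariant cohomology.
\end{proposition}

\begin{proof}
Consider any bounded family of holomorphic $A$ on the unit disc, with $\chi=\chi(A)$ close enough to $f$ modulo $x^m$. On a small fixed disc, the discriminant of $\chi$ has exactly $c$ zeros, all close to $0$. Let $d$ be the monic polynomial with these zeros, and divide:
$$\chi=f+b+d^kh,\qquad\deg_xb<m.$$
Then $b=0$ if and only if $\chi\equiv f\bmod x^m$, because either condition forces $d=x^c$. All the polynomials $\chi_s=\chi-sd^kh$, for $0\le s\le1$, have the same $d$ and $b$.

We look for a root of $\chi_s$ in $\cO_r[y]/\chi$ of the form $y_s=y+w\,\partial_y\chi$. In this ring $\partial_y\chi$ divides $d$. After removing the factor $(\partial_y\chi)^2$, the equation becomes
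$$w+w^2(\cdots)=s\,d^{k-2}(\cdots),$$
where the brackets are polynomials in $w$ with bounded coefficients. For small $r$, the contraction principle gives a unique small solution. Put $A_s=y_s(A)$. Then $A_0=A$ and $\chi(A_s)=\chi_s$. So $\sigma(A)=A_1$ lies in $\cU_r$. It lies in $\cX_r$ exactly when $JA\in\cX^m$, and $\sigma(A)=A$ when $\chi(A)\in\cB$.

Apply this to a neighborhood of the intersection of $\cX^m$ with a large open ball. By excision and semialgebraic triviality, that neighborhood has the same relative cohomology as $\cA^m$. The maps $JA_s$ give a homotopy of pairs from its inclusion to $J\sigma$. So $\sigma^*$ is surjective.

The maps $\sigma((1-s)JA+sA)$ give a homotopy of pairs from $\sigma J$ to the inclusion $\cN_1\subset\cU_r$. By Lemma \ref{normal}, $J^*\sigma^*$ is an isomorphism. Hence $\sigma^*$ and $J^*$ are both isomorphisms.
\end{proof}

\section{Stokes data and harmonic maps}\label{secstokes}

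\subsection{Stokes data}
For the roots $y_i$ of $f$, put $\lambda_i(x)=\re\int_0^xy_i\,dx$. Divide the plane into closed sectors $\Sigma_1,\dots,\Sigma_s$ so that the following hold for all $i\ne j$ and $0<|x|\le20$.
\begin{enumerate}
\item[(a)] $\re(x(y_i-y_j))\neq0$ in an angular neighborhood of each boundary ray.
\item[(b)] $\re(\eta_kx(y_i-y_j))\ne0$ on $\Sigma_k$, for some constant $\eta_k$ close to $\sqrt{-1}$.
\end{enumerate}
Thin sectors with general rays and general $\eta_k$ satisfy these conditions for the leading terms of the Puiseux series. They then satisfy them for the series themselves, after we rescale $x$ again. By (a), the order of the $\lambda_i$ is constant near each ray.

\begin{definition}
A \textbf{Stokes datum} is a tuple $S=(g_1,\dots,g_s)$ of elements of $GL_n(\FF)/T$, with the columns of $g_k$ labeled by the roots over $\Sigma_k$. We require that on each ray, ordering the columns of the two adjacent frames by increasing $\lambda_i$ gives the same flag.

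The \textbf{size} of $S$ is $\max_k\log\|g_k^{\pm1}\|$. Let $\cS$ be the space of Stokes data, and let $\cS_{\le a}$ be the compact subset of size at most $a$.
\end{definition}

By semialgebraic triviality, $\cS_{\le a}$ is a deformation retract of $\cS$ for all large $a$.

\begin{lemma}\label{stokes}
The space $\cS$ is a manifold. Taking the flags on the rays gives an equivariant fiber bundle with contractible fibers
$$\cS\longrightarrow K\times_T\big(\FF^{n(n-1)/2}\times X(\beta)\big).$$
The tautological $T$-torsor pulls back to the torsor of the columns of $g_1$, in some order.
\end{lemma}

\begin{proof}
Call a loop of $n$ distinct points in $\CC$ \emph{positive} if the arguments of all differences strictly increase. Subdivide such a loop finely, at times when the real parts are distinct. Assign a flag to each division point, so that the relative position of consecutive flags is the permutation of the real parts. On a short arc each pair of points crosses at most once, so lengths of permutations add under refinement. Hence the resulting space of flags is independent of the subdivision, and is unchanged by a homotopy through positive loops. The graded lines of consecutive flags are canonically identified.

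The flags of a Stokes datum form this space for the loop $(\int_0^xy_i\,dx)$ on a small circle. The frames that give a prescribed pair of flags form a torsor under the product of a unipotent group and $\mathbb R_{>0}^n$. So the fibers are contractible.

The linear homotopy from $\int_0^xy_i\,dx$ to $xy_i$ passes through positive loops. In the loop $xy_i$ we may delay the rotation of the factor $x$ until the $y_i$ have finished their motion. The loop then reads as $\beta$ followed by two half twists. Its space of flags consists of the sequences $F_0,\dots,F_N$ of type $\beta$, together with a flag $F_-$ transverse to $F_0$ and $F_N$. Move $F_0$ to standard position by $K$, and then $F_-$ by a unique unitriangular matrix. This gives the stated description.
\end{proof}

Let $t$ be a large parameter. Let $\mathcal M=GL_n(\FF)/K$ be the space of Hermitian metrics on $\FF^n$. It is a symmetric space of nonpositive curvature, and we write $\operatorname{dist}$ for its distance.

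\begin{definition}
Given a frame $g_k$, let $h_k(x)\in\mathcal M$ be the metric in which its columns are orthogonal, with lengths $e^{t\lambda_i(x)}$. A map $h$ to $\mathcal M$ is \textbf{$\epsilon$-close} to $S$ on a set $D$ if $\operatorname{dist}(h,h_k)\le\epsilon t$ on $D\cap\Sigma_k$ for all $k$.
\end{definition}

Below, the letter $C$ denotes constants independent of $t$ and $\epsilon$.

\begin{lemma}\label{flags}
Consider two frames of size at most $\epsilon t$, labeled by the roots over a boundary ray, and let $t$ be large.
\begin{enumerate}
\item If they define the same flag, then their metrics are within $C\epsilon t$ of each other in an angular neighborhood of the ray.
\item For each $r>0$ there is $\gamma>0$ with the following property. If $\epsilon\le\gamma$ and the metrics are within $2\epsilon t$ at the point of the ray with $|x|=r$, then the flags are within $e^{-\gamma t}$ of each other.
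\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be the transition matrix and $\Lambda=\operatorname{diag}(\lambda_i)$. The distance between the metrics is comparable to $\max\log\|e^{t\Lambda}u^{\pm1}e^{-t\Lambda}\|$. In (1), $u$ is triangular and conjugation does not increase any entry. In (2), the entries with $\lambda_i>\lambda_j$ satisfy $|u_{ij}|\le e^{C\epsilon t-t(\lambda_i-\lambda_j)}$.
\end{proof}

\subsection{Harmonic maps}
Let $h$ be a harmonic map from a disc to $\mathcal M$. It splits the trivial connection as
$$d=\nabla-\tfrac t2(A\,dx+A^*d\bar x),$$
where $\nabla$ is unitary and $A$ is holomorphic for $\nabla^{0,1}$. For $\FF=\HH$, the metric gives a holomorphic symplectic form for which $A$ is self-adjoint. We write $\chi(h)=\chi(A)$. For example, each $h_k$ is harmonic with $\chi(h_k)=f$. We use three known results.
\begin{enumerate}
\item[(H1)] \cite{Ham} A smooth map from the boundary circle to $\mathcal M$ has a unique harmonic extension to the disc.
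\item[(H2)] \cite{Don} Given $A$ holomorphic on a closed disc, a smooth metric on the boundary extends uniquely to a metric for which $\nabla-\frac t2(A\,dx+A^*d\bar x)$ is flat. Here $\nabla$ is the Chern connection.
\item[(H3)] \cite{Sim}, \cite[\S2]{Moc} Let $t\ge1$. If $\chi(h)$ is bounded on a disc, then $|A|_h$ is bounded on each smaller disc. On an open set where the roots of $\chi(h)$ also stay apart, the spectral projectors of $A$ satisfy $|\pi_i-\pi_i^*|+|\nabla\pi_i|\le Ce^{-\gamma t}$ on compact subsets. The constants depend only on the bounds and the sets.
\end{enumerate}
The solutions in (H1) and (H2) depend continuously on the data. By uniqueness they respect the symplectic form and the group actions.

Let $\cH_t(r,\delta)$ be the space of smooth harmonic maps on $|x|\le r$ with $h(0)=1$ and $\sup|\chi(h)-f|<\delta$.

\begin{lemma}\label{extend}
Let $r\le5$ and $\delta>0$. There is $\epsilon>0$ such that the following holds for large $t$. Suppose that $S$ has size at most $\epsilon t$, that $h$ is harmonic on $|x|\le2r$, and that $h$ is $\epsilon$-close to $S$ on $|x|=2r$. Then $h$ is $\delta$-close to $S$ on $|x|\le2r$, and $|\chi(h)-f|<\delta$ on $|x|\le r$.
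\end{lemma}

\begin{proof}
Take any sequence of such data with $\epsilon\to0$ and $t\to\infty$. On slightly enlarged sectors, the functions $u_k=\operatorname{dist}(h,h_k)/t$ are subharmonic \cite{SY}. They are uniformly bounded, by the maximum principle for $\operatorname{dist}(h,1)$. By Lemma \ref{flags}(1), their differences on overlaps tend to zero.

So their regularized upper limits glue to a bounded subharmonic function on the punctured disc. Comparison with harmonic measure on each sector shows that this function tends to $0$ at the outer circle. It therefore vanishes, and $u_k\to0$ uniformly away from the origin. On a disc $|x|\le\rho$, the maximum principle gives $\operatorname{dist}(h,1)\le C\rho t+o(t)$. Hence $u_k\to0$ uniformly.

Let $\Pi$ be parallel transport along the geodesic from $h_k(x)$ to $h(x)$. In nonpositive curvature, the second variation formula gives
$$\Delta\operatorname{dist}(h,h_k)^2\ge2\,|dh-\Pi\,dh_k|^2.$$
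Integrating against a cutoff function shows that $(dh-\Pi\,dh_k)/t\to0$ locally in $L^2$. Parallel transport in a symmetric space preserves invariant polynomials. So $|\chi(h)-f|^{1/n}\to0$ locally in $L^1$ on the punctured disc. The coefficients of $\chi(h)-f$ are holomorphic. By the mean value inequality and the maximum principle, they tend to zero uniformly on $|x|\le r$.
\end{proof}

\subsection{From harmonic maps to Stokes data}
We need a version of Levinson's asymptotic theorem in two variables.

\begin{lemma}\label{levinson}
Let $\Lambda$ be a smooth real diagonal matrix on a parallelogram $Q$. Suppose that each difference of two diagonal entries is strictly monotone, in the same sense, along all segments parallel to one pair of sides. Suppose that it is also strictly monotone along each of the other two sides.

If $d-t\,d\Lambda-\Omega$ is flat and $\sup|\Omega|$ is small, then it has a fundamental solution $\Upsilon e^{t\Lambda}$ with $|\Upsilon-1|\le C\sup|\Omega|$. The constants depend only on $Q$. The solution is continuous in the data and equivariant for $T\rtimes\bS$.
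\end{lemma}

\begin{proof}
For each $(i,j)$, contract $Q$ along the segments onto a side, and then along that side onto a vertex, so that $\Lambda_i-\Lambda_j$ never decreases. Conjugate the homotopy operator of the Poincar\'e lemma by $e^{t(\Lambda_i-\Lambda_j)}$. This gives a homotopy operator $\mathsf K$ for $d_t=d-t[d\Lambda,\cdot]$ on matrix-valued forms. Its exponential factors are at most $1$, so its norm is bounded independently of $t$.

Solve $\Upsilon=1+\mathsf K(\Omega\Upsilon)$ by iteration. Flatness means $d_t\Omega=\Omega\wedge\Omega$. Together with $d_t\mathsf K+\mathsf Kd_t=1$, this shows that the iteration converges in $C^1$, and that $D=d_t\Upsilon-\Omega\Upsilon$ satisfies $D=\mathsf K(\Omega\wedge D)$. Hence $D=0$.
\end{proof}

\begin{proposition}\label{wkb}
There is $r_1\in(0,1/2]$ with the following property. For each small $\epsilon>0$, all small $\delta$ and all large $t$, there is a continuous equivariant map
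$$w_t:\cH_t(1,\delta)\to\cS_{\le\epsilon t}$$
such that $h$ is $\epsilon$-close to $w_t(h)$ on $|x|\le r_1$. The lines spanned by the columns of $g_1$ are equivariantly identified with the eigenspaces of $A$ at a point of $\Sigma_1$.
\end{proposition}

\begin{proof}
\textbf{Step 1, a frame on each sector.} Choose $\rho\ll\epsilon$. In the coordinate $\log x$, let $Q_k\subset\Sigma_k\cap\{0<|x|<1\}$ be a parallelogram with two sides on the boundary rays and two sides parallel to $\eta_k$. Choose it to contain the part of the sector where $\rho\le|x|\le1/2$.

Let $\pi_i'$ be the spectral projectors of the $\FF$-linear Hermitian operator $\eta_kxA+(\eta_kxA)^*$. By (b) and (H3), the quantities $\pi'_i-\pi_i$ and $\nabla\pi'_i$ are exponentially small on $Q_k$. So is the curvature of $\nabla$, which is a constant multiple of $t^2[A,A^*]$.

Take an orthonormal eigenbasis at the center of $Q_k$, and transport it along straight lines by the connection $\sum\pi'_i\nabla\pi'_i$. This frame is well defined up to $T$. In it the flat connection is $d-t\,d\Lambda-\Omega$, with $\Omega$ exponentially small. Here the $\Lambda_i$ are the real parts of primitives of the roots of $\chi(h)$, normalized to equal $\lambda_i$ at the center.

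For small $\delta$, conditions (a) and (b) allow us to apply Lemma \ref{levinson}. It gives a flat frame $g_k$ with $\operatorname{dist}(h,h_k)\le\rho t$ on $Q_k$. On $|x|\le\rho$ both maps vary by at most $C\rho t$, by (H3), where $C$ does not depend on $\rho$. So $\operatorname{dist}(h,h_k)\le C\rho t$ on $\Sigma_k\cap\{|x|\le1/2\}$. Taking $x=0$ shows that $g_k$ has size at most $C\rho t$.

\textbf{Step 2, correcting the frames.} By Lemma \ref{flags}(2), the two flags on each ray are within $e^{-\gamma t}$ of each other, with $\gamma$ independent of $\epsilon$. Embed $(GL_n(\FF)/T)^s$ as a closed semialgebraic submanifold of an orthogonal representation of $K\rtimes\bS$. Let $\mathrm{err}(z)$ be the sum over the rays of the distances between the two flags, for an invariant semialgebraic metric. This function vanishes exactly on $\cS$.

By the \L ojasiewicz inequality and the polynomial growth of semialgebraic functions \cite[\S2.6]{BCR}, there is an exponent $a$ with two properties. The distance from $z$ to $\cS$ is at most $(2+|z|)^a\,\mathrm{err}(z)^{1/a}$. If that distance is at most $(2+|z|)^{-a}$, then the nearest point of the manifold $\cS$ is unique and depends continuously on $z$.

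Our tuple $z=(g_k)$ has $|z|\le e^{C\rho t}$. So we may define $w_t(h)$ to be its nearest point in $\cS$. This multiplies each $g_k$ on the right by $1+O(e^{-\gamma't})$, with $\gamma'>0$ independent of $\epsilon$. Choose $r_1$ so that $|\lambda_i-\lambda_j|\le\gamma'$ on $|x|\le r_1$. On that disc the metrics $h_k$ move by a bounded amount, which proves the estimate. Each step carries the $T$-torsor of frames along, which proves the last claim.
\end{proof}

\subsection{The homotopy equivalence}
We relate harmonic maps to representations by two maps.

Let $A\in\fp(\cO_2)$ with $|\chi(A)-f|<\delta$. Solve (H2) on the unit disc, with the standard metric on the boundary. Trivialize the flat bundle by its fiber at $0$, made orthonormal by a positive matrix. This defines an equivariant map $A\mapsto D_t(A)\in\cH_t(1,\delta)$.

Conversely, let $h\in\cH_t(r,\delta)$. On $|x|=r/2$, form the metric $H_A$ of Lemma \ref{normal}, using $h$ in place of the standard metric. Take the holomorphic frame that is orthonormal for $H_A$ and positive at $0$. In this frame $A$ becomes a matrix $A'$ that is normal on $|x|=r/2$. The reflection argument of Lemma \ref{normal} bounds $A'$ on $|x|\le r$. So for small $\delta$, independently of $t$, it lies in any given neighborhood of $Y_{r/2}$ in $\fp(\cO_{r/2})$. The compact analytic set $Y_{r/2}$ is a neighborhood retract, and retracting $A'$ defines
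$$\nu:\cH_t(r,\delta)\to Y_{r/2}.$$

\begin{lemma}\label{inverse}
\begin{enumerate}
\item For $r\le1$, the map $\nu D_t:\cX_2\to Y_{r/2}$ is a homotopy equivalence.
\item Given $\delta$, for small $\delta'$ the map $D_t\nu:\cH_t(4,\delta')\to\cH_t(1,\delta)$ is homotopic to restriction.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the map is $A\mapsto gAg^{-1}$, where $g\in G(\cO_{r/2})$ and $g(0)$ is a product of two positive matrices. So $A\mapsto g$ is null-homotopic, and Lemma \ref{normal} applies. In (2), first move $\nu(h)$ linearly to $A'$. Then move the metric on $|x|=1$ along geodesics from the standard one to $h$, and use the uniqueness in (H2).
\end{proof}

\begin{theorem}\label{htpy}
For suitable $\epsilon$ and large $t$, the equivariant map $\mu=w_tD_t:\cX_2\to\cS$ is a homotopy equivalence, both for $\FF=\HH$ and on the fixed loci $\FF=\CC$.
\end{theorem}

\begin{proof}
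Given $S$, join the maps $h_k$ on $|x|=2r$ by geodesic interpolation near the rays. Take the harmonic extension $h$, and translate it by the positive matrix $g$ that moves $h(0)$ to $1$. Call the result $\Theta_r(S)$. If $S$ has size at most $\epsilon t$, the boundary values of $h$ are $C\epsilon$-close to $S$, by Lemma \ref{flags}(1).

\textbf{(Injectivity.)} Take $r=r_1/2$, and choose $\delta_1$ so that $\nu$ is defined on $\cH_t(r,\delta_1)$. By Lemma \ref{extend}, for small $\epsilon$ and large $t$ we have $\Theta_r(\cS_{\le\epsilon t})\subset\cH_t(r,\delta_1)$. Fix such an $\epsilon$, and then $\delta$ as in Proposition \ref{wkb}.

On $|x|=r_1$, both $D_t(A)$ and the boundary values that define $\Theta_r(\mu(A))$ are $C\epsilon$-close to $\mu(A)$. By convexity of the distance, so is the geodesic homotopy between them. By Lemma \ref{extend}, its harmonic extensions give a homotopy from $D_t$ to $\Theta_r\mu$ inside $\cH_t(r,\delta_1)$. By Lemma \ref{inverse}(1), $\nu\Theta_r\mu$ is a homotopy equivalence. Since $\cS_{\le\epsilon t}$ is a deformation retract of $\cS$ for large $t$, the map $\mu$ is injective on homotopy groups, including $\pi_0$.

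\textbf{(Surjectivity.)} Fix a compact deformation retract $\cS_{\le a}$ of $\cS$. By Lemma \ref{extend}, for large $t$ the map $\Theta_4$ sends it into $\cH_t(4,\delta')$. Moreover $\Theta_4(S)$ is $\epsilon$-close to $gS$, and $\log\|g^{\pm1}\|=o(t)$, uniformly in $S$.

By Lemma \ref{flags}(2) at radius $r_1$, the flags of $w_t\Theta_4(S)$ and of $gS$ are exponentially close. So the flags of $g^{-1}w_t\Theta_4(S)$ converge uniformly to those of $S$. The positive matrices form a contractible set. By Lemma \ref{stokes}, $w_t\Theta_4$ is therefore homotopic to the inclusion of $\cS_{\le a}$. By Lemma \ref{inverse}(2), so is $\mu\nu\Theta_4$. Hence $\mu$ is surjective on homotopy groups.

Both spaces have the homotopy type of finite complexes, so $\mu$ is a homotopy equivalence.
\end{proof}

Together with Lemma \ref{stokes}, this proves Theorem \ref{mainhtpy}.

\section{Homology of $\Hilb^\ell(C,0)$}

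\begin{proposition}\label{compare}
For sufficiently divisible $m$, there is an isomorphism of graded groups $V\cong U$ that identifies the two leading filtrations.
\end{proposition}

\begin{proof}
\textbf{Step 1, framings.} Let $\cN\subset\cN_1$ be the submanifold where $A(1)$ is diagonal, with its eigenvalues in a fixed order. Put $Y=\cN\cap Y_1$. Then $\cN_1=K\times_T\cN$. By Proposition \ref{jets}, $V$ and $\tilde V$ are the equivariant cohomology groups of $(\cN,\cN\setminus Y)$ for $T_\CC$ and $\tilde T$, and $\Phi$ is restriction.

The eigenspaces of $A$ at the points of a path in the punctured disc form isomorphic equivariant bundles on $Y_1$. So by Proposition \ref{wkb} and Lemma \ref{stokes}, the equivalence $\mu:Y_1\to\cS$ lifts to the $T$-torsors, for a suitable order of the eigenvalues. Divide these torsors by the free action of $K$. We obtain a $\tilde T$-equivariant map $Y_\HH\to X_\HH$. It is a homotopy equivalence, and it restricts to a homotopy equivalence $Y_\CC\to X_\CC$.

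\textbf{Step 2, duality.} In particular $Y_\CC$ is connected and $Y_\HH$ is simply connected. So $\cN_\HH$ is orientable near $Y_\HH$, and so is the fixed locus $\cN_\CC$ of the circle.

For a compact connected group $\Gamma$, define the equivariant homology of a $\Gamma$-space $Z$ by
$$H^\Gamma_i(Z)=H_{i+\dim(\mathbb E/\Gamma)}(Z\times_\Gamma\mathbb E),$$
where $\mathbb E$ is a highly connected closed manifold with a free action. An equivariant map that is a homotopy equivalence induces an isomorphism on these groups.

Since $Y$ is compact, Poincar\'e duality identifies $V$ and $\tilde V$ with the equivariant homology of $Y_\CC$ and $Y_\HH$. It also identifies $U$ and $\tilde U$ with the equivariant homology of $X_\CC$ and $X_\HH$. So $V\cong U$ and $\tilde V\cong\tilde U$, up to shifts of degree. All four groups begin in degree $0$, by Theorems \ref{hilbside} and \ref{knotside}. So the shifts vanish. It follows that $\cN_\CC$ has real codimension $2N$ in $\cN_\HH$, as $X_\CC$ does in $X_\HH$.

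\textbf{Step 3, leading coefficients.} Let $\iota$ denote the inclusion of the fixed locus. Let $e_1$ be the Euler class of the representation $\HH^N/\CC^N$ of $T_\CC\times\bS$. The submanifold $X_\CC\subset X_\HH$ is the transverse zero locus of an equivariant map to this representation. Hence
$$\iota_*\Psi(u)=e_1u\qquad\text{in }H_*^{T_\CC\times\bS}(X_\HH)$$
for every $u\in\tilde U$.

By Step 1 the same identity holds on $Y_\HH$. Regard it as an identity in the cohomology of $\cN_\HH$ with supports, and restrict it to $\cN_\CC$. We obtain
$$e_2\,\Psi(u)=e_1\,\Phi(u)\qquad\text{in }V[\tau],$$
where $e_2$ is the Euler class of the normal bundle of $\cN_\CC$.

The circle acts on both normal bundles with weights $\pm1$. So $e_1$ and $e_2$ are each equal to $\pm\tau^N$ plus lower powers of $\tau$. Therefore $\Phi(u)$ and $\Psi(u)$ have the same degree and, up to sign, the same leading coefficient.
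\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{reduction} we may assume that $f$ is reduced. Take $m$ sufficiently divisible. Theorem \ref{hilbside}, Proposition \ref{compare} and Theorem \ref{knotside} give
$$H_j(\Hilb^\ell(C,0);\ZZ)\cong\frac{P_\ell V^{2\ell-j}}{P_{\ell-1}V^{2\ell-j}}\cong\frac{P_\ell U^{2\ell-j}}{P_{\ell-1}U^{2\ell-j}}\cong\HHH^{a=0}_{\ell,j}(L;\ZZ).$$
\end{proof}

\end{document}
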